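\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{thm}{Theorem}
\newtheorem{problem}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\title{Ginibre statistics for randomly perturbed quantized tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
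\keywords{Non-self-adjoint operators; random perturbations; local eigenvalue statistics}

\begin{document}
\begin{abstract}
We consider the quantization of a complex-valued function on the torus $\T^{2d}$, perturbed by a polynomially small complex Gaussian matrix. For $d\geq2$ we prove that the eigenvalues, observed at the scale of their mean spacing around a typical point of the spectrum, converge to the Ginibre point process. The only assumption on the function is that the Poisson bracket of its real and imaginary parts is non-zero almost everywhere. The local statistics of such operators had been determined only in dimension one, by Nonnenmacher and Vogel, and the limit is different there.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the fine structure of the spectrum of quantized observables on the torus $\T^{2d}=\R^{2d}/\Z^{2d}$ under weak noise. A smooth complex-valued function $p(x,\xi)=\sum_{j,l\in\Z^d}\widehat p(j,l)e^{2\pi i(j\cdot x+l\cdot\xi)}$ is quantized by the matrices
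\begin{equation}\label{i1}
p_N=\sum_{j,l\in\Z^d}\widehat p(j,l)W_{j,l},\qquad
(W_{j,l}u)(k)=e^{i\pi(2j\cdot k+j\cdot l)/N}u(k+l).
\end{equation}
They act on $\ell^2((\Z/N\Z)^d)$ and have size $n=N^d$. A model case is
\begin{equation}\label{i2}
p(x,\xi)=\sum_{k=1}^d\big(\cos2\pi x_k+i\cos2\pi\xi_k\big),
\end{equation}
for which $p_N$ is a real potential plus an imaginary hopping term. For $d=1$ this is the Scottish flag matrix.

Call a random matrix \emph{Ginibre} if its entries are independent with law $\mathcal N_\C(0,1)$. We study
\begin{equation}\label{i3}
P^\delta=p_N+\delta Q,\qquad \delta=N^{-\gamma},\quad \gamma>d+\tfrac12,
\end{equation}
where $Q$ is an $n\times n$ Ginibre matrix and $\gamma$ is fixed. The macroscopic distribution of the eigenvalues was found by Christiansen and Zworski \cite{CZ} and by Vogel \cite{Vo}.

\begin{thm}[\cite{CZ,Vo}]\label{thm:weyl}
Let $d\geq 2$, and let $\Omega\subset\C$ be an open square such that $\Vol\{|p-z|^2\leq t\}=\mO(t)$ uniformly for $z$ near $\partial\Omega$. Then
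\[
\E\,\#(\spec(P^\delta)\cap\Omega)=n\big(\Vol(p^{-1}(\Omega))+o(1)\big).
\]
\end{thm}

This form follows from \cite[Theorem 3]{Vo}, with the parameters there set to $\kappa=1$, $\alpha=CN^{-1}$, $\varepsilon=N^{-1}(\log N)^2$ and $r=N^{-1/2}$.

Neighbouring eigenvalues are thus typically at distance $n^{-1/2}$, but Theorem \ref{thm:weyl} does not describe their correlations on that scale. For pseudodifferential operators on the line, these were determined by Nonnenmacher and Vogel \cite{NV}. In their setting the energy shell $p^{-1}(z)$ is a finite set. Under a random matrix perturbation, the rescaled eigenvalues converge to the zeros of the determinant of a matrix of Gaussian entire functions, whose size is half the cardinality of the shell. In the simplest case one obtains the zeros of a single such function, which is not the Ginibre process. As far as we know, the following has remained open.

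\begin{problem}\label{pb}
Determine the local eigenvalue statistics of a weakly perturbed non-self-adjoint semiclassical operator in dimension $d\geq2$.
\end{problem}

There are two obstacles. The number of quasimodes now grows like $N^{d-1}$. More seriously, the Poisson bracket $\{\operatorname{Re}p,\operatorname{Im}p\}$ has mean zero on each component of the energy shell \cite[Lemma 8.1]{MS}, so it vanishes somewhere on it. One therefore loses the gap that separates the quasimodes from the other singular vectors when $d=1$.

We solve Problem \ref{pb} for the operators \eqref{i3}, at typical points of the spectrum. The limit is the Ginibre process, and it does not depend on $p$, $d$ or $\gamma$.

\section{Main result}\label{sec:main}

Let $d\geq2$ and $p\in C^\infty(\T^{2d})$. With $\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g$, we assume that
\begin{equation}\label{m1}
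b:=\tfrac1i\{p,\overline p\}=-2\{\operatorname{Re}p,\operatorname{Im}p\}\neq0\quad\text{almost everywhere on }\T^{2d}.
\end{equation}
This holds for every real analytic $p$ whose bracket is not identically zero, and in particular for \eqref{i2}.

Let $\cU\subset p(\T^{2d})$ be the open set of regular values attained by $p:\T^{2d}\to\R^2$. For $z\in\cU$ let $\omega_z$ be the Liouville measure on $p^{-1}(z)$, defined by $d\rho=d\omega_z\,dz$, where $dz$ is the area measure. Its total mass $\nu(z)$ is smooth and positive on $\cU$. By \eqref{m1} and Sard's theorem, $p_*(d\rho)=1_\cU\,\nu(z)\,dz$. We rescale the spectrum around $z\in\cU$ by setting
\begin{equation}\label{m2}
\cZ_{N,z}=\sum_{\lambda\in\spec(P^\delta)}\delta_{(\lambda-z)/\theta},\qquad
\theta=\theta_N(z)=(\pi n\,\nu(z))^{-1/2}.
\end{equation}
Let $\cZ_\infty$ be the \emph{Ginibre process}, the determinantal process on $\C$ with kernel
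\[
\pi^{-1}\exp\big(w\overline{w'}-|w|^2/2-|w'|^2/2\big).
\]
It is stationary, and it is the limit in law of the spectrum of an $M\times M$ Ginibre matrix as $M\to\infty$ \cite{Gi,HKPV}.

\begin{thm}\label{thm:main}
Let $d\geq2$, let $p$ satisfy \eqref{m1}, and let $P^\delta$ be as in \eqref{i3}. Then, for every $\varphi\in C_c(\C;[0,\infty))$,
\[
\int_\cU\Big|\E\,e^{-\cZ_{N,z}(\varphi)}-\E\,e^{-\cZ_\infty(\varphi)}\Big|\,\nu(z)\,dz\longrightarrow0,\qquad N\to\infty.
\]
\end{thm}

Laplace functionals characterize convergence in law of point processes. The theorem therefore says that the law of $\cZ_{N,z}$ tends to that of $\cZ_\infty$, in measure with respect to $z$. The same statistics appear when one samples the spectrum of a single realization.

\begin{cor}\label{cor:main}
Under the assumptions of Theorem \ref{thm:main},
\[
\int_\cU e^{-\cZ_{N,z}(\varphi)}\,\nu(z)\,dz\longrightarrow\E\,e^{-\cZ_\infty(\varphi)}\quad\text{in probability.}
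\]
\end{cor}

Some assumption such as \eqref{m1} is necessary. If $d=2$ and $p=p(x)$, then $p_N$ is diagonal. The eigenvalues of $P^\delta$ then lie within $\delta\|Q\|\ll n^{-1/2}$ of the points $p(k/N)$, which locally form a finite union of lattices.

We do not prove convergence at every individual $z$, although Proposition \ref{prop:fixed} gives a sufficient condition for it. We also do not treat non-Gaussian perturbations.

The proof builds on the scheme of \cite{Vo}, which goes back to Hager and Sj\"ostrand \cite{HS}. A Grushin problem isolates the few small singular values of $p_N-z$, and eigenvalues are counted through the logarithm of the resulting effective determinant. For the Weyl law, rough bounds on this determinant suffice. We show that it has the form
\[
\det\big(G+wB+L(w)+\text{small}\big),
\]
where $G$ is a Ginibre matrix of size comparable to $N^{d-1}$ and $w$ is the rescaled spectral parameter. The zeros of $\det(G+wB)$ have Ginibre statistics. The term $L(w)$ comes from the region where $b$ is small. It has small rank, but we have no useful a priori bound on its norm.

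To dispose of $L(w)$ we use the Weyl law itself. The term $wB$ already produces the full Weyl density, and a sharp inequality for Gaussian log-determinants shows that $L(w)$ can only add eigenvalues on average. By Theorem \ref{thm:weyl} there are none to spare, so $L(w)$ has no effect for most $z$.

\subsection{Related results}
The closest earlier work is \cite{NV}, described above. Macroscopic laws for weakly perturbed non-normal matrices are also known for Berezin--Toeplitz operators \cite{Ol} and for banded and twisted Toeplitz matrices \cite{BPZ}. See \cite{VZ} for a general statement on log-determinants, and \cite{Ba} for further results on Toeplitz matrices.

Ginibre statistics for a deterministic matrix plus $\delta Q$ have been obtained from exact formulas when $n\delta^2$ is of order one \cite{ASS,Zh}. Maltsev and Osman \cite{MO} reach $n\delta^2\geq n^{-1/3+\epsilon}$, under resolvent assumptions on the deterministic part. In \eqref{i3} we have $n\delta^2<n^{-1}$, and $\delta$ may be an arbitrarily large negative power of $n$.

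Several of our tools are borrowed. The Landau level count of Section \ref{sec:SC} is in the spirit of Demailly \cite{De}, and uses coherent states on the torus as in \cite{BD}. The existence of quasimodes where $b>0$ is a classical phenomenon, see \cite{Zw,BU}. Expanding a normalized characteristic polynomial in orthogonal terms is the method of \cite{BCG}. Determinants of Gaussian analytic matrices were studied by Krishnapur \cite{Kr}.

\subsection{Outline of this paper}
Section \ref{sec:SC} computes traces at distance $N^{-1/2}$ from the energy shell. Section \ref{sec:SV} uses them to describe the small singular values of $p_N-z$. In Section \ref{sec:GP} we derive the effective determinant, and in Section \ref{sec:RM} we study its zeros. Theorem \ref{thm:main} is proved in Section \ref{sec:count}, and Corollary \ref{cor:main} in Section \ref{sec:WC}. The inequality for log-determinants is proved in Appendix \ref{app}.

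\subsection{Notation}
We put $h=1/(2\pi N)$ and $b_\pm=\max(\pm b,0)$. The operator norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_\HS$. We write $e_k(X)$ for the $k$-th elementary symmetric function of the eigenvalues of $X$.

We call $z\in\cU$ \emph{admissible} if $b\neq0$ holds $\omega_z$-almost everywhere. By \eqref{m1}, almost every $z\in\cU$ is admissible. In Sections \ref{sec:SC}--\ref{sec:GP} we fix an admissible $z$, and constants may depend on it.

The mean of $u$ over the circle $|w|=s$ is denoted by $\langle u\rangle_s$. If $f$ is holomorphic near $\{|w|\leq s\}$ and $f(0)\neq0$, Jensen's formula reads
\begin{equation}\label{jensen}
\cJ_s(f):=\sum_{f(w)=0}\log^+\frac{s}{|w|}=\langle\log|f|\rangle_s-\log|f(0)|.
\end{equation}

\section{Semiclassical calculus}\label{sec:SC}

\subsection{Products and translations}
The matrices in \eqref{i1} are unitary and satisfy
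\[
W_{j,l}W_{j',l'}=e^{i\pi(l\cdot j'-j\cdot l')/N}W_{j+j',l+l'}.
\]
Expanding the exponential gives the usual calculus \cite{CZ,Vo}. For $\chi,\psi\in C^\infty(\T^{2d})$ the matrix $\chi_N$ is bounded uniformly in $N$, we have $\chi_N^*=(\overline\chi)_N$, and
\[
\chi_N\psi_N=(\chi\#\psi)_N,\qquad \chi\#\psi\sim\chi\psi+\frac{h}{2i}\{\chi,\psi\}+\dots
\]
The terms of this expansion are bidifferential expressions in $\chi$ and $\psi$. In particular $\chi_N\psi_N=\mO(h^\infty)$ when the supports are disjoint. If $\chi>0$, then $\chi_N=(\sqrt\chi)_N^2+\mO(h)\geq-\mO(h)$. The operator
\begin{equation}\label{s1}
a=h^{-1/2}(p_N-z)\quad\text{satisfies}\quad aa^*-a^*a=b_N+\mO(h).
\end{equation}

For each of the $n^2$ grid points $v\in(N^{-1}\Z/\Z)^{2d}$, one of the $W_{j,l}$, denoted by $W_v$, satisfies $W_v^*\chi_NW_v=\chi(\cdot+v)_N$. The $W_v$ act irreducibly, so $\sum_vW_v^*TW_v=n(\tr T)I$ for every matrix $T$. Hence, for any unit vector $\phi$,
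\begin{equation}\label{s2}
\tr T=n\int_{\T^{2d}}\langle T\phi_{v(\rho)},\phi_{v(\rho)}\rangle\,d\rho,\qquad\phi_v=W_v\phi,
\end{equation}
where $v(\rho)$ is the grid point nearest to $\rho$.

\subsection{Traces near the energy shell}

\begin{prop}\label{prop:trace}
Let $\chi\in C^\infty(\T^{2d})$, $f\in C_c([0,\infty))$ and $g\in C_b([0,\infty))$ be real-valued. Then
\[
\frac1{nh}\tr\big(\chi_N\,g(aa^*)f(a^*a)\big)\longrightarrow
\pi\int\chi\,|b|\sum_{k\geq0}f(k|b|+b_-)\,g(k|b|+b_+)\,d\omega_z .
\]
\end{prop}

\begin{proof}
1. For $u\in\mathcal S(\R^d)$ put
\[
(\Pi u)(k)=N^{-d/2}h^{-d/4}\sum_{l\in\Z^d}u\big(h^{-1/2}(k/N+l)\big).
\]
By Riemann sums, $\langle\Pi u,\Pi u'\rangle\to\langle u,u'\rangle$ uniformly on bounded subsets of $\mathcal S$. A direct computation gives $W_{j,l}\Pi=\Pi\,e^{2\pi i\sqrt h(j\cdot y+l\cdot D_y)}$. Therefore
\[
W_v^*(a-\zeta_v)W_v\,\Pi=\Pi\,\ell_{v,h},\qquad\zeta_v=h^{-1/2}(p(v)-z),
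\]
where $\ell_{v,h}$ is the Weyl quantization on $\R^d$, with Planck constant $1$, of
\[
Y\longmapsto h^{-1/2}\big(p(v+\sqrt hY)-p(v)\big).
\]
The same identity holds for the adjoints. These symbols are $\mO(|Y|)$, with uniformly bounded derivatives of every positive order. So the $\ell_{v,h}$ are equicontinuous on $\mathcal S$. As $v\to\rho$ and $h\to0$, they converge to $\ell=dp(\rho)\cdot(y,D_y)$, which satisfies $[\ell,\ell^*]=b(\rho)$.

In \eqref{s2} we take $\phi=\Pi u_0/\|\Pi u_0\|$, where $u_0$ is the normalized standard Gaussian.

2. By step 1, each word in $a-\zeta_v$ and its adjoint maps $\phi_v$ to a uniformly bounded vector. Hence $\|(a^*a-|\zeta_v|^2)^K\phi_v\|\leq C_K(1+|\zeta_v|)^K$. Since $f$ has compact support, it follows that
\begin{equation}\label{s3}
\|f(a^*a)\phi_v\|\leq C_K(1+|\zeta_v|)^{-K}\quad\text{for every }K.
\end{equation}

3. Suppose that $v\to\rho$ and $\zeta_v\to\zeta$, and write $\ell_\zeta=\zeta+\ell$. By step 1, the expectation in $\phi_v$ of any word in $a,a^*$ tends to the expectation in $u_0$ of the same word in $\ell_\zeta,\ell_\zeta^*$.

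The spectral measures of $\ell_\zeta^*\ell_\zeta$ and $\ell_\zeta\ell_\zeta^*$ at $u_0$ have $k$-th moments at most $C^kk!$. They are thus determined by their moments, and polynomials are dense in their $L^2$ spaces. We approximate $f$ and $g$ by polynomials in these spaces. Since $\|(\chi_N-\chi(\rho))\phi_v\|\to0$, we obtain
\begin{equation}\label{s4}
\langle\chi_Ng(aa^*)f(a^*a)\phi_v,\phi_v\rangle\longrightarrow
\chi(\rho)\langle g(\ell_\zeta\ell_\zeta^*)f(\ell_\zeta^*\ell_\zeta)u_0,u_0\rangle .
\end{equation}

4. Near $p^{-1}(z)$ we use the coordinates $(\rho,\zeta)\in p^{-1}(z)\times\C$ in which $p=z+\sqrt h\,\zeta$. The volume element is $h(1+\mO(\sqrt h|\zeta|))\,d\omega_z\,d\zeta$. By \eqref{s2}, \eqref{s3} and dominated convergence, the limit we want is the integral of the right hand side of \eqref{s4} against $d\omega_z(\rho)\,d\zeta$.

If $b(\rho)>0$, then $\ell$ is unitarily equivalent to $\sqrt b\,\mathfrak a\otimes I$, where $\mathfrak a$ is the annihilation operator on $L^2(\R)$. The displacement operators $\mathcal D_\alpha$, $\alpha\in\C$, satisfy \cite[Chapter 1]{Fo}
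\[
\mathcal D_\alpha^*\mathfrak a\mathcal D_\alpha=\mathfrak a+\alpha,\qquad\int\mathcal D_\alpha^*T\mathcal D_\alpha\,d\alpha=\pi(\tr T)I.
\]
The integral over $\zeta$ is therefore $\chi(\rho)\,\pi b\sum_kf(kb)g((k+1)b)$. If $b(\rho)<0$, the roles of $\ell$ and $\ell^*$ are exchanged. The set where $b=0$ is $\omega_z$-negligible.
\end{proof}

\section{Small singular values}\label{sec:SV}

Let $t_1\leq\dots\leq t_n$ be the singular values of $p_N-z$. Choose orthonormal bases $(u_j)$ and $(v_j)$ such that $(p_N-z)u_j=t_jv_j$. The next result says that almost all the singular values lying well below $\sqrt h$ are in fact $\mO(h^\infty)$.

\begin{prop}\label{prop:sv}
Fix $C_0,K>0$. There exist $m>0$ and a sequence $\kappa=\kappa_N\to0$, with $\kappa\geq1/\log N$, such that $M=\#\{j:t_j\leq\kappa\sqrt h\}$ has the following properties.
\begin{enumerate}
\item[(a)] $M=(m+o(1))nh$. In particular $M\to\infty$.
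\item[(b)] Uniformly for $|\lambda-z|\leq C_0h$, the matrix $p_N-\lambda$ has at least $(1-o(\kappa^2))M$ singular values that are at most $N^{-K}$.
\item[(c)] We have
\[
\sum_{j\leq M<i}t_i^{-2}\big(|\langle u_j,v_i\rangle|^2+|\langle u_i,v_j\rangle|^2\big)\geq(\pi\nu(z)-o(1))\,n.
\]
\end{enumerate}
\end{prop}

\begin{proof}
1. We first keep $\kappa>0$ fixed and write $M(\kappa)$ for $M$. Let $m=\pi\int b_+\,d\omega_z$. We apply Proposition \ref{prop:trace} with $\chi=g=1$ and with continuous functions $f$ on either side of $1_{[0,\kappa^2]}$. This gives
\begin{equation}\label{v1}
m-o(1)\leq\frac{M(\kappa)}{nh}\leq m+2\pi\kappa^2\,\omega_z(|b|\leq2\kappa^2)+o(1).
\end{equation}
The same argument applies to $\overline p$ and $\overline z$, for which the singular values are the same and $b$ changes sign. Letting $\kappa\to0$, we find that also $m=\pi\int b_-\,d\omega_z$. Hence $m>0$.

2. Let $g_0(t)=t^{-1}1_{t>\kappa^2}$. The first of the two sums in (c) equals
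\[
h^{-1}\tr\big(g_0(aa^*)1_{[0,\kappa^2]}(a^*a)\big).
\]
It does not increase when the two functions are replaced by continuous minorants $g,f\geq0$. We choose these with $f(0)=1$ and $g(t)=1/t$ for $t\geq2\kappa^2$. The terms $k=0$ in Proposition \ref{prop:trace} then give the lower bound $(\pi\omega_z(b>2\kappa^2)-o(1))n$. The second sum is treated in the same way, using $\overline p$. Their total is at least
\begin{equation}\label{v2}
\big(\pi\,\omega_z(|b|>2\kappa^2)-o(1)\big)n.
\end{equation}

3. We next construct quasimodes. Given $\eta>0$, choose $\chi\in C^\infty(\T^{2d};[0,1])$, supported in $\{b>0\}$, with
\[
\pi\int(1-\chi)^2b_+\,d\omega_z\leq\eta.
\]
Choose a smooth $V\geq0$ that vanishes near $\supp\chi$ and satisfies $b+V>0$ everywhere. For $|\lambda-z|\leq C_0h$ put
\[
a_\lambda=h^{-1/2}(p_N-\lambda)=a+\mO(h^{1/2}),\qquad A=a_\lambda a_\lambda^*+V_N.
\]
By \eqref{s1} we have $A\geq a_\lambda^*a_\lambda+c$ for some $c>0$ and all large $N$. Moreover $a_\lambda a_\lambda^*\leq A+C$. So $A^{-1}$, $A^{-1}a_\lambda$ and $A^{-1}a_\lambda^*$ are uniformly bounded. For smooth $\psi$, the calculus gives
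\[
[\psi_N,A]=a_\lambda^*[\psi_N,a_\lambda]+a_\lambda[\psi_N,a_\lambda^*]+\mO(h),
\]
and the two commutators on the right are $\mO(h^{1/2})$. Thus $A^{-1}[\psi_N,A]=\mO(h^{1/2})$.

Let $Y=A^{-1}a_\lambda\chi_N$. Take cutoffs $\psi^0,\dots,\psi^r$ such that $\psi^0=1$ near $\supp\chi$, $\psi^{i+1}=1$ near $\supp\psi^i$, and $V=0$ near $\supp\psi^r$. Both $(1-\psi^{i+1}_N)a_\lambda\chi_N$ and $[\psi_N^{i+1},A]\psi^i_N$ are $\mO(h^\infty)$. Therefore
\[
(1-\psi^{i+1}_N)Y=A^{-1}[\psi_N^{i+1},A]\,(1-\psi_N^i)Y+\mO(h^\infty).
\]
By induction $V_NY=\mO(h^{r/2})$, and $r$ is arbitrary. Hence $\Xi=\chi_N-a_\lambda^*Y$ satisfies
\begin{equation}\label{v3}
a_\lambda\Xi=V_NY=\mO(h^\infty).
\end{equation}

4. Let $\mathcal H_0$ be the range of $\pi_0=1_{[0,\kappa_0^2]}(a^*a)$. For $u\in\mathcal H_0$,
\[
\|a_\lambda^*Yu\|\leq C\|a_\lambda\chi_Nu\|\leq C(\kappa_0+h^{1/2})\|u\|,
\]
with $C$ independent of $\kappa_0$. We fix $\kappa_0$ so small that $C\kappa_0\leq1/8$ and $2\pi\kappa_0^2\nu(z)\leq\eta$. Proposition \ref{prop:trace}, applied with the symbol $(1-\chi)^2$, gives
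\[
\|(1-\chi_N)\pi_0\|_\HS^2\leq(2\eta+o(1))nh.
\]
So $\|(1-\chi_N)u\|\leq\|u\|/2$ on a subspace of $\mathcal H_0$ of codimension at most $(8\eta+o(1))nh$. On this subspace $\|\Xi u\|\geq\|u\|/4$ for large $N$.

We now use \eqref{v1}, \eqref{v3} and the min-max principle. Since $\eta$ is arbitrary, $p_N-\lambda$ has at least $(m-o(1))nh$ singular values below $N^{-K}$, uniformly in $\lambda$.

5. As $z$ is admissible, $\omega_z(|b|\leq2\kappa^2)\to0$ when $\kappa\to0$. If $\kappa_N\to0$ slowly enough, then (a), (b) and (c) follow from \eqref{v1}, \eqref{v2} and step 4.
\end{proof}

\section{Grushin problem}\label{sec:GP}

Fix $s>0$ and let $\theta$ be as in \eqref{m2}. Since $d\geq2$, we have $\theta=\mO(h)$. We apply Proposition \ref{prop:sv} with $K=\gamma+1$ and with $C_0$ such that $2s\theta\leq C_0h$. Put $\tau=\kappa\sqrt h$, so that
\begin{equation}\label{g1}
\theta^2/\tau^2\leq C/(\kappa^2M)\longrightarrow0.
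\end{equation}
Throughout this section $|w|\leq2s$.

\subsection{Grushin problem for the unperturbed operator}
We use the basis $(u_j)$ in the source space and the basis $(v_j)$ in the target space, and split the indices into $j\leq M$ and $j>M$. The identity is then represented by the unitary matrix $\Gamma=(\langle u_j,v_i\rangle)_{i,j}$, and $p_N-z-\theta w$ is represented by
\[
P(w)=\begin{pmatrix}T_1-\theta w\Gamma_{11}&-\theta w\Gamma_{12}\\-\theta w\Gamma_{21}&T_2-\theta w\Gamma_{22}\end{pmatrix},\qquad T_1\oplus T_2=\diag(t_j).
\]
By \eqref{g1}, the inverse $R(w)=(T_2-\theta w\Gamma_{22})^{-1}$ exists and has norm at most $2/\tau$. Equivalently, the Grushin problem of \cite[Section 5]{Vo}, built on $u_1,\dots,u_M$ and $v_1,\dots,v_M$, is well posed. Up to sign, its effective Hamiltonian is the Schur complement $S(w)$ of the lower right block. With
\[
E_-(w)=\begin{pmatrix}I&\theta w\Gamma_{12}R(w)\end{pmatrix},\qquad
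E_+(w)=\begin{pmatrix}I\\ \theta wR(w)\Gamma_{21}\end{pmatrix},
\]
we have $\|E_\pm\|\leq2$ and $E_-(w)P(w)=\begin{pmatrix}S(w)&0\end{pmatrix}$.

Suppose that $x=(x_1,x_2)$ satisfies $\|P(w)x\|\leq N^{-K}\|x\|$. Then
\[
x_2=R(w)\big((P(w)x)_2+\theta w\Gamma_{21}x_1\big)
\]
has norm at most $\|x\|/2$. Hence $\|x_1\|\geq\|x\|/2$ and $\|S(w)x_1\|\leq4N^{-K}\|x_1\|$. By Proposition \ref{prop:sv}(b) and the singular value decomposition of $S(w)$,
\begin{equation}\label{g2}
\delta^{-1}S(w)=L(w)+\mO(N^{-1}),\qquad\rank L(w)=o(\kappa^2)M,
\end{equation}
uniformly in $w$, with the error in operator norm. We will not need any regularity of $L$ in $w$.

\subsection{Grushin problem for the perturbed operator}
In these bases $Q$ is still a Ginibre matrix. Let $G=Q_{11}$ be its upper left $M\times M$ block, and let $\widetilde Q$ be obtained from $Q$ by replacing this block by zero. The matrices $G$ and $\widetilde Q$ are independent.

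\begin{prop}\label{prop:eff}
There are numbers $\varepsilon=\varepsilon_N\to0$ and events $\mathcal A_N$, depending only on $\widetilde Q$ and of probability tending to $1$, on which the following holds. The eigenvalues of $P^\delta$ of the form $z+\theta w$, $|w|<2s$, are given with multiplicity by the zeros of $\det(G+H(w))$. Here $H$ is holomorphic and depends only on $\widetilde Q$. For $|w|\leq s$ it can be written as
\begin{equation}\label{g3}
H(w)=wB+L(w)+E(w),
\end{equation}
where
\begin{equation}\label{g4}
\begin{gathered}
\|B\|_\HS^2\geq(1-\varepsilon)M,\qquad(1+\rank L(w))(1+\|B\|^2)\leq\varepsilon M,\\
\|E(w)\|_\HS^2\leq\varepsilon M,\qquad\|E(0)\|_\HS^2\leq\varepsilon M/\log M.
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
1. With probability tending to $1$ we have $\|\widetilde Q\|\leq9\sqrt n$. Then $R^\delta(w)=(R(w)^{-1}+\delta Q_{22})^{-1}$ exists and has norm at most $4/\tau$. We multiply $P(w)+\delta Q$ by the block triangular matrices that make $P(w)$ block diagonal. This does not change the Schur complement, which is therefore $\delta(G+H(w))$ with
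\[
H(w)=\delta^{-1}S(w)+E_-\widetilde QE_+-\delta\,E_-\widetilde Q\,(0\oplus R^\delta)\,\widetilde QE_+ .
\]
This proves the statement about eigenvalues. The last term has norm $\mO(\delta n/\tau)$. Since $\gamma>d+\frac12$, this is $\mO(N^{-c})$ for some $c>0$.

2. Put $\Theta_+=T_2^{-1}\Gamma_{21}$ and $\Theta_-=\Gamma_{12}T_2^{-1}$. The resolvent identity gives $E_-\widetilde QE_+=wB+E_1(w)$, where
\begin{align*}
B&=\theta\,(Q_{12}\Theta_++\Theta_-Q_{21}),\\
E_1(w)&=\theta^2w^2\big(Q_{12}R\,\Gamma_{22}\Theta_++\Theta_-\Gamma_{22}R\,Q_{21}+\Gamma_{12}R\,Q_{22}R\,\Gamma_{21}\big).
\end{align*}
For deterministic $X,X'$ we have $\E\|XQ_{ij}X'\|_\HS^2=\|X\|^2_\HS\|X'\|_\HS^2$. Also $\|\Gamma_{12}\|_\HS^2$ and $\|\Gamma_{21}\|_\HS^2$ are at most $M$. Hence
\[
\E\|E_1(w)\|_\HS^2\leq C\theta^4\tau^{-4}M^2\leq C\kappa^{-4}=o(M).
\]
By subharmonicity, the same bound holds with $\sup_{|w|\leq s}$ inside the expectation. Note that $E_1(0)=0$. Together with \eqref{g2} and step 1, this gives \eqref{g3} and the second line of \eqref{g4}, with probability tending to $1$.

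3. The matrix $Q_{12}\Theta_+$ has the law of $G'(\Theta_+^*\Theta_+)^{1/2}$, where $G'$ is an $M\times M$ Ginibre matrix. The analogous statement holds for $\Theta_-Q_{21}$. So, with probability tending to $1$,
\[
\|B\|\leq6\theta\sqrt M/\tau\leq C/\kappa.
\]
With \eqref{g2}, this gives the second inequality in \eqref{g4}.

Finally, $B$ is a centred Gaussian vector in the Hilbert--Schmidt space. Its covariance operator has norm at most $2\theta^2/\tau^2\to0$. By Proposition \ref{prop:sv}(c) and \eqref{m2}, the trace of this operator is
\[
M\theta^2\big(\|\Theta_+\|_\HS^2+\|\Theta_-\|_\HS^2\big)\geq(1-o(1))M.
\]
The first inequality in \eqref{g4} follows from Chebyshev's inequality.
\end{proof}

\section{Perturbation by a random matrix}\label{sec:RM}

In this section $G$ is an $M\times M$ Ginibre matrix and all other data are deterministic. Limits are taken along a sequence with $M\to\infty$.

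\subsection{Almost linear pencils}

\begin{prop}\label{prop:lin}
Let $D(w)$ be an $M\times M$ matrix function, holomorphic near $\{|w|\leq s\}$. Suppose that for some matrices $B$,
\[
\frac{\|B\|_\HS^2}M\to1,\qquad\frac{\|B\|^2}M\to0,\qquad\sup_{|w|\leq s}\frac{\|D(w)-wB\|^2_\HS}M\to0.
\]
Then the zeros of $\det(G+D(w))$ converge in law to $\cZ_\infty$ in the disc $|w|<s$.
\end{prop}

\begin{proof}
1. Write $G=U\diag(\sigma_i)V^*$ with $\sigma_1\leq\dots\leq\sigma_M$, where $U,V$ are Haar unitary and $U,V,\sigma$ are independent. Put
\[
x_i=\frac1{M\sigma_i^2},\qquad X_r=\sum_{i>r}x_i.
\]
The variable $1/x_1$ is exponential with mean $1$ \cite{Ed}.

Let $G'$ consist of $M-r$ columns of $G$. The diagonal entries of $(G'^*G')^{-1}$ are reciprocals of Gamma variables of shape $r+1$, and so have mean $1/r$. By Cauchy interlacing,
\begin{equation}\label{r1}
\E X_r\leq M^{-1}\E\tr(G'^*G')^{-1}\leq1/r.
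\end{equation}
For $y>0$ define
\[
\mathcal K(y)=\sum_{I\subset\{1,\dots,M\}}|I|!\,y^{|I|}\prod_{i\in I}x_i=\int_0^\infty e^{-t}\prod_i(1+tyx_i)\,dt.
\]
If $yX_r\leq1/2$, then $\mathcal K(y)\leq\int_0^\infty e^{-t/2}(1+tyx_1)^r\,dt$. By \eqref{r1}, $\mathcal K(y)$ is therefore tight as $M\to\infty$, for each fixed $y$.

2. For a matrix $D$ we expand in principal minors:
\begin{equation}\label{r2}
f_D:=\frac{\det(G+D)}{\det G}=\sum_I\det(U^*DV)_{I,I}\prod_{i\in I}\sigma_i^{-1}.
\end{equation}
We condition on $\sigma$. By the Schur orthogonality relations for the exterior powers of the unitary group, the minors in \eqref{r2} are mutually orthogonal in $L^2$. For $|I|=k$, these relations also give
\[
\E|\det(U^*DV)_{I,I}|^2=\binom Mk^{-2}e_k(D^*D)\leq k!\,\Big(\frac{e^2\|D\|_\HS^2}{M^2}\Big)^k.
\]
Here we used $e_k(D^*D)\leq\|D\|_\HS^{2k}/k!$ and $\binom Mk\geq M^k/(e^kk!)$.

Let $f^r_D$ be the part of \eqref{r2} with $I\subset\{1,\dots,r\}$. Whenever $e^2\|D\|_\HS^2\leq yM$, we obtain
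\begin{equation}\label{r3}
\begin{aligned}
\E\big[|f_D|^2\,\big|\,\sigma\big]&\leq\mathcal K(y),\\
\E\big[|f_D-f_D^r|^2\,\big|\,\sigma\big]&\leq yX_r\int_0^\infty te^{-t}\prod_i(1+tyx_i)\,dt\leq CyX_r\,\mathcal K(2y).
\end{aligned}
\end{equation}

The map $D\mapsto f_D$ is holomorphic with values in $L^2(dU\,dV)$. By \eqref{r3} and Cauchy's inequality it is Lipschitz on each ball of the norm $M^{-1/2}\|\cdot\|_\HS$, with a tight Lipschitz constant.

Integrating these bounds over $|w|=s$ gives three statements, for locally uniform convergence in the open disc. The functions $w\mapsto f_{wB}$ are tight. The difference $f_{D(w)}-f_{wB}$ tends to $0$ in probability. The difference $f_{wB}-f^r_{wB}$ tends to $0$ in probability as $r\to\infty$, uniformly in $M$.

3. Let $U_r,V_r$ be the first $r$ columns of $U,V$. Then
\[
f^r_{wB}=\det\big(I+w\diag(\sqrt{x_i})_{i\leq r}\,Z\big),\qquad Z=\sqrt M\,U_r^*BV_r.
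\]
We can realize $U_r=g(g^*g)^{-1/2}$ and $V_r=g'(g'^*g')^{-1/2}$, with independent $M\times r$ Ginibre matrices $g,g'$. Both $g^*g/M$ and $g'^*g'/M$ tend to $I$ in probability.

Given $g'$, the matrix $M^{-1/2}g^*Bg'$ has independent Gaussian rows with covariance $g'^*B^*Bg'/M$. This covariance tends to $I$ in probability, because $\tr B^*B/M\to1$ and $\tr(B^*B)^2/M^2\to0$. Thus $Z$ converges in law to an $r\times r$ Ginibre matrix. It is independent of $\sigma$.

4. The limit of $Z$ does not depend on $B$, and $B=I$ satisfies our assumptions. Every subsequence therefore has a further subsequence along which $f_{D(w)}$ and $f_{wI}$ converge in law to the same random holomorphic function. This function equals $1$ at $w=0$. By Hurwitz's theorem the two zero sets have the same limit. The zeros of $f_{wI}$ are the eigenvalues of $-G$, which converge to $\cZ_\infty$.
\end{proof}

\subsection{Pencils with a term of small rank}
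For an $M\times M$ matrix $D$ let
\[
\Psi(D)=\E\log|\det(G+D)|-\E\log|\det G|.
\]
Lemma \ref{lem:psi} in the appendix states that
\begin{equation}\label{r4}
\frac14\log\det\Big(I+\frac2MD^*D\Big)\leq\Psi(D)\leq\frac{1+\log M}{2M}\|D\|_\HS^2.
\end{equation}
For small $D$ the left hand side is close to $\|D\|_\HS^2/(2M)$. The next proof relies on this exact constant. Note that the mean of $\sum\log^+(s/|w|)$ over the points of $\cZ_\infty$ is $s^2/2$.

\begin{prop}\label{prop:rank}
Let $H$ be holomorphic near $\{|w|\leq s\}$ and satisfy \eqref{g3} and \eqref{g4}, with $\varepsilon\to0$. Let $\cJ=\cJ_s(\det(G+H))$. Then $\liminf\E\cJ\geq s^2/2$. If moreover $\E\cJ\to s^2/2$, then the zeros of $\det(G+H(w))$ converge in law to $\cZ_\infty$ in the disc $|w|<s$.
\end{prop}

\begin{proof}
1. We remove $L(0)$ by a second Schur complement. Let $M'=M-\rank L(0)$, so that $M'/M\to1$. Choose a unitary matrix $(F,F_\perp)$ whose first block has $M'$ columns and satisfies $F^*L(0)=0$.

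Write $Z(w)=G+H(w)$. Almost surely $F_\perp^*Z(0)$ has full rank. Choose a unitary matrix $(K,K_\perp)$, depending measurably on $F_\perp^*G$ alone, such that the $M'$ columns of $K$ span $\ker F_\perp^*Z(0)$. Put
\begin{align*}
G_0&=F^*GK,\qquad q(w)=\det(F_\perp^*Z(w)K_\perp),\\
D(w)&=F^*H(w)K-F^*Z(w)K_\perp\big(F_\perp^*Z(w)K_\perp\big)^{-1}F_\perp^*Z(w)K.
\end{align*}
Then $q(0)\neq0$ and $qD$ is holomorphic. Up to a constant of modulus one,
\[
\det Z(w)=q(w)\det(G_0+D(w)).
\]
The functions $q$ and $D$ depend only on the pair $(F_\perp^*G,\,F^*GK_\perp)$. By unitary invariance, $G_0$ is an $M'\times M'$ Ginibre matrix independent of this pair.

Let $B_0=F^*BK$. By \eqref{g4}, $\|B_0\|_\HS^2=\|B\|_\HS^2-o(M)$. Furthermore $D(0)=F^*E(0)K$, and
\[
D(w)=wB_0+L_0(w)+F^*E(w)K,\qquad\rank L_0(w)\leq\rank L(w)+\rank L(0).
\]
We apply \eqref{jensen} and average over $G_0$. With $\Psi$ now defined in dimension $M'$, this gives
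\begin{equation}\label{r5}
\E\cJ=\E\big[\cJ_s(q)+\langle\Psi(D)\rangle_s-\Psi(D(0))\big].
\end{equation}
By \eqref{g4} and the upper bound in \eqref{r4}, we have $\Psi(D(0))=o(1)$. Here and in step 2, all $o(\cdot)$ terms are deterministic and uniform in $w$.

2. Fix $w$ with $|w|=s$ and $q(w)\neq0$. Let $\pi_1$ be the orthogonal projection onto $\ker L_0(w)$, and put
\[
D_1=D(w)\pi_1,\qquad D_2=D(w)(I-\pi_1).
\]
The term $L_0(w)$ does not contribute to $D_1$. By \eqref{g4} we have $\|B_0(I-\pi_1)\|_\HS^2=o(M)$. Consequently
\begin{equation}\label{r6}
\|D_1-wB_0\|_\HS^2=o(M),\qquad\|D_1\|^2=o(M).
\end{equation}
Let $c=2/M'$. Since $DD^*=D_1D_1^*+D_2D_2^*$,
\begin{align*}
\det(I+cD^*D)&=\det(I+cD_1D_1^*)\,\det\big(I+cD_2^*(I+cD_1D_1^*)^{-1}D_2\big)\\
&\geq\exp\big((1-o(1))\,c\,\|D_1\|_\HS^2\big)\,\big(1+\|D_2\|_\HS^2/M\big).
\end{align*}
Put
\[
\beta=\|B\|_\HS^2/M\geq1-\varepsilon,\qquad\Delta(w)=M^{-1/2}\|D(w)-wB_0\|_\HS.
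\]
By \eqref{r6}, $M^{-1/2}\|D_2\|_\HS=\Delta(w)+o(1)$. The lower bound in \eqref{r4} now yields
\[
\Psi(D(w))\geq(1-o(1))\frac{\beta s^2}2+\frac14\log(1+\Delta(w)^2)-o(1).
\]
Inserting this in \eqref{r5}, we get
\begin{equation}\label{r7}
\E\cJ\geq(1-o(1))\frac{\beta s^2}2+\E\cJ_s(q)+\frac14\E\langle\log(1+\Delta^2)\rangle_s-o(1).
\end{equation}
The two expectations on the right are non-negative, which proves the first claim.

3. Assume that $\E\cJ\to s^2/2$. By \eqref{r7}, $\beta\to1$, and both $\cJ_s(q)$ and $\langle\log(1+\Delta^2)\rangle_s$ tend to $0$ in probability.

Fix $s'<s''<s$. A zero of $q$ in $|w|\leq s''$ would contribute at least $\log(s/s'')$ to $\cJ_s(q)$. So with probability tending to $1$ there is no such zero, and $D$ is holomorphic on that disc.

The function $\log|q|^2+\log(1+\Delta^2)$ is the logarithm of the squared norm of a holomorphic vector. It is thus subharmonic, and bounded above by its Poisson integral over $|w|=s$. We subtract the Poisson--Jensen formula for $\log|q|^2$. On the event just described, Harnack's inequality bounds the Green function terms and gives
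\[
\sup_{|w|\leq s'}\log(1+\Delta(w)^2)\leq C_{s,s',s''}\big(\cJ_s(q)+\langle\log(1+\Delta^2)\rangle_s\big).
\]
Hence $\sup_{|w|\leq s'}\Delta\to0$ in probability. We condition on $(F_\perp^*G,\,F^*GK_\perp)$ and apply Proposition \ref{prop:lin} to $G_0$, $D$ and $B_0$. This proves convergence in $|w|<s'$, and $s'<s$ is arbitrary.
\end{proof}

\section{Counting eigenvalues}\label{sec:count}

For $z\in\cU$ and $s>0$ put
\[
\cJ_{N}(z)=\sum_{\lambda\in\spec(P^\delta)}\log^+\frac{s\,\theta_N(z)}{|\lambda-z|}.
\]

\subsection{A criterion at a fixed point}

\begin{prop}\label{prop:fixed}
If $z$ is admissible, then $\liminf\E\cJ_N(z)\geq s^2/2$. Along any subsequence on which $\E\cJ_N(z)\to s^2/2$, the process $\cZ_{N,z}$ converges in law to $\cZ_\infty$ in the disc $|w|<s$.
\end{prop}

\begin{proof}
Let $Y_N=\E[\cJ_N(z)\,|\,\widetilde Q]\geq0$. By Proposition \ref{prop:eff}, we may apply Proposition \ref{prop:rank} to any sequence of values of $\widetilde Q$ taken from the events $\mathcal A_N$. Hence $\inf_{\mathcal A_N}Y_N\geq s^2/2-o(1)$, which gives the first claim.

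If $\E Y_N\to s^2/2$, this lower bound forces $Y_N\to s^2/2$ in probability. So there are events $\mathcal A_N'\subset\mathcal A_N$, depending only on $\widetilde Q$ and of probability tending to $1$, on which the convergence is uniform. We apply the second part of Proposition \ref{prop:rank} to arbitrary sequences taken from $\mathcal A_N'$. It shows that the conditional Laplace functionals of $\cZ_{N,z}$ in the disc converge, uniformly on $\mathcal A_N'$, to those of $\cZ_\infty$. It remains to take expectations.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
1. Choose $s$ with $\supp\varphi\subset\{|w|<s\}$, and let $U\subset\cU$ be a closed disc. The hypothesis of Theorem \ref{thm:weyl} holds for every square whose closure lies in $\cU$. Therefore $n^{-1}\E\sum_\lambda\delta_\lambda\to\nu(z)\,dz$ vaguely on $\cU$.

Only eigenvalues within $\mO(n^{-1/2})$ of $U$ contribute to $\int_U\cJ_N(z)\,dz$. Since $\int_\C\log^+(r/|u|)\,du=\pi r^2/2$, each of them contributes at most
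\[
(1+o(1))\frac{\pi s^2\theta_N(\lambda)^2}2=(1+o(1))\frac{s^2}{2n\,\nu(\lambda)}.
\]
It follows that
\begin{equation}\label{c1}
\limsup_{N\to\infty}\int_U\E\cJ_N(z)\,dz\leq\frac{s^2}2\,|U|.
\end{equation}

2. By Proposition \ref{prop:fixed} and dominated convergence, the negative part of $\E\cJ_N(z)-s^2/2$ tends to $0$ in $L^1(U)$. By \eqref{c1}, so does the positive part.

Every subsequence thus has a further subsequence along which $\E\cJ_N(z)\to s^2/2$ for almost every $z\in U$. For admissible $z$ with this property, Proposition \ref{prop:fixed} gives
\[
\E\,e^{-\cZ_{N,z}(\varphi)}\longrightarrow\E\,e^{-\cZ_\infty(\varphi)}.
\]
By dominated convergence, the integral over $U$ in Theorem \ref{thm:main} tends to $0$, and it does so along the full sequence. Finitely many such discs cover all but an arbitrarily small part of the probability measure $\nu(z)\,dz$. This completes the proof. \qed

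\section{Weak convergence of the empirical statistics}\label{sec:WC}

\begin{proof}[Proof of Corollary \ref{cor:main}]
1. It suffices to prove the statement with $\nu$ replaced by a function $\psi\in C_c(\cU;[0,\infty))$, and with the limit multiplied by $\int\psi$. For a point configuration $\cZ$ put
\[
\Phi_u(\cZ)=e^{-\cZ(\varphi(\cdot-u))}.
\]
Let $\Phi^R$ be the average of $\Phi_u$ over $|u|\leq R$.

For fixed $R$ and $|u|\leq R$, the map $z\mapsto z'=z+\theta_N(z)u$ tends to the identity in $C^1$ near $\supp\psi$. Moreover, $\cZ_{N,z'}$ is the image of $\cZ_{N,z}$ under $w\mapsto(1+o(1))(w-u)$. Hence
\[
|\Phi_0(\cZ_{N,z'})-\Phi_u(\cZ_{N,z})|\leq o(1)\,\cZ_{N,z}(\{|w|\leq R'\})
\]
for some fixed $R'$. The last factor has bounded integral against $\psi(z)\,dz$, since each of the $n$ eigenvalues contributes $\mO(1/n)$. Changing variables and averaging over $u$, we get
\begin{equation}\label{w1}
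\int\Phi_0(\cZ_{N,z})\psi(z)\,dz=\int\Phi^R(\cZ_{N,z})\psi(z)\,dz+o(1).
\end{equation}

2. Let $c=\E\Phi_0(\cZ_\infty)$. We apply Theorem \ref{thm:main} to translates of $\varphi$ and to sums of two translates. This gives
\[
\int\E\,|\Phi^R(\cZ_{N,z})-c|^2\psi(z)\,dz\longrightarrow\E\,|\Phi^R(\cZ_\infty)-c|^2\int\psi(z)\,dz.
\]
The Laplace functionals of $\cZ_\infty$ are Fredholm determinants of a kernel of modulus $\pi^{-1}e^{-|w-w'|^2/2}$. So $\E[\Phi_u\Phi_{u'}(\cZ_\infty)]\to c^2$ as $|u-u'|\to\infty$. The right hand side above therefore tends to $0$ as $R\to\infty$. Together with \eqref{w1}, this proves the corollary.
\end{proof}

\appendix
\section{Estimate on the mean log-determinant}\label{app}

\begin{lem}\label{lem:psi}
Let $G$ be an $M\times M$ Ginibre matrix. Then \eqref{r4} holds for every complex $M\times M$ matrix $D$.
\end{lem}

\begin{proof}
1. By unitary invariance we may take $D=\diag(s_1,\dots,s_M)$ with $s_1\geq\dots\geq s_M\geq0$. Let $D_i=\diag(s_1,\dots,s_i,0,\dots,0)$, and fix $i$.

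Delete row $i$ from $G+D_{i-1}$. What remains is an $(M-1)\times M$ Gaussian matrix $X$, whose mean $C$ is supported in the first $i-1$ columns. Let $u$ be a unit vector spanning $\ker X$. The determinant is linear in row $i$, so
\[
\frac{\det(G+D_i)}{\det(G+D_{i-1})}=\frac{g+s_iu_i}{g},\qquad g=\sum_jG_{ij}u_j.
\]
Here $g$ has law $\mathcal N_\C(0,1)$ and is independent of $X$. For $y\in\C$, rotation invariance gives
\[
\E\log\Big|\frac{g+y}g\Big|=\E\log^+\frac{|y|}{|g|}=\frac12\int_0^{|y|^2}\frac{1-e^{-t}}t\,dt.
\]
Since $(1+t)^{-1}\leq(1-e^{-t})/t\leq1$, we find
\begin{equation}\label{a1}
\tfrac12\E\log(1+s_i^2|u_i|^2)\leq\Psi(D_i)-\Psi(D_{i-1})\leq\tfrac12s_i^2\,\E|u_i|^2.
\end{equation}

2. The columns $i,\dots,M$ of $X$ are exchangeable, so $\E|u_i|^2\leq1/(M-i+1)$. These weights increase with $i$, while $s_i$ decreases. Summing \eqref{a1} and using Chebyshev's sum inequality, we obtain the upper bound in \eqref{r4}.

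3. For the lower bound we show that
\begin{equation}\label{a2}
\E\log(1+s_i^2|u_i|^2)\geq\E\log(1+s_i^2\beta),
\end{equation}
where $\beta$ is the squared modulus of one coordinate of a uniform unit vector in $\C^M$. For $i=1$ there is equality, so let $i>1$.

For a fixed unit vector $u$, the variables $Xu$ and $X|_{u^\perp}$ are independent. We apply the Kac--Rice formula \cite[Chapter 6]{AW} to the equation $Xu=0$ on projective space. It shows that the line $\ker X$ has a density, with respect to the uniform measure, proportional to
\begin{equation}\label{a3}
e^{-\|Cu\|^2}\,\E\big|\det(X|_{u^\perp})\big|^2
=e^{-\|Cu\|^2}\sum_{k=0}^{M-1}(M-1-k)!\;e_k\big(C(I-uu^*)C^*\big).
\end{equation}
For the equality, expand the determinant in minors of the Gaussian part. These minors are mutually orthogonal, and one of size $j$ has second moment $j!$.

Write $u=(\sqrt t\,u',\sqrt{1-t}\,u'')$, with unit vectors $u'\in\C^{i-1}$ and $u''\in\C^{M-i+1}$. Under the uniform measure, $t$, $u'$ and $u''$ are independent. We have $Cu=\sqrt t\,C(u',0)$. So \eqref{a3} depends only on $(t,u')$, and it is non-increasing in $t$, because each $e_k$ is monotone on positive semidefinite matrices.

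The function $\log(1+s_i^2(1-t)|u''_1|^2)$ depends only on $(t,u'')$ and is also non-increasing in $t$. Two non-increasing functions of $t$ are positively correlated. Integrating first in $t$, and then in $u'$ and $u''$, proves \eqref{a2}.

4. We have $\E\beta=1/M$ and $\E\beta^2\leq2/M^2$. For $x\geq0$, the function
\[
\beta\longmapsto\frac{\log(1+x\beta)}\beta=\int_0^x\frac{dt}{1+t\beta}
\]
is convex and non-increasing. We apply Jensen's inequality under the law of $\beta$ weighted by $M\beta$, whose mean is at most $2/M$. This gives
\[
\E\log(1+x\beta)\geq\tfrac12\log(1+2x/M).
\]
Combining this with \eqref{a1} and \eqref{a2}, and summing over $i$, we obtain the lower bound in \eqref{r4}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} I.~Afanasiev, M.~Shcherbina and T.~Shcherbina, \emph{Universality of the second correlation function of the deformed Ginibre ensemble}, preprint (2024).

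\bibitem{AW} J.-M.~Aza\"is and M.~Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.

\bibitem{Ba} A.~Basak, \emph{Spectral properties of random perturbations of non-normal Toeplitz matrices}, arXiv:2509.13274.

\bibitem{BPZ} A.~Basak, E.~Paquette and O.~Zeitouni, \emph{Regularization of non-normal matrices by Gaussian noise: the banded Toeplitz and twisted Toeplitz cases}, Forum Math. Sigma \textbf{7} (2019).

\bibitem{BCG} C.~Bordenave, D.~Chafa\"i and D.~Garc\'ia-Zelada, \emph{Convergence of the spectral radius of a random matrix through its characteristic polynomial}, Probab. Theory Related Fields \textbf{182} (2022).

\bibitem{BU} D.~Borthwick and A.~Uribe, \emph{On the pseudospectra of Berezin--Toeplitz operators}, Methods Appl. Anal. \textbf{10} (2003).

\bibitem{BD} A.~Bouzouina and S.~De Bi\`evre, \emph{Equipartition of the eigenfunctions of quantized ergodic maps on the torus}, Comm. Math. Phys. \textbf{178} (1996).

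\bibitem{CZ} T.~J.~Christiansen and M.~Zworski, \emph{Probabilistic Weyl laws for quantized tori}, Comm. Math. Phys. \textbf{299} (2010), 305--334.

\bibitem{De} J.-P.~Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985).

\bibitem{Ed} A.~Edelman, \emph{Eigenvalues and condition numbers of random matrices}, SIAM J. Matrix Anal. Appl. \textbf{9} (1988), 543--560.

\bibitem{Fo} G.~B.~Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem{Gi} J.~Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. \textbf{6} (1965), 440--449.

\bibitem{HS} M.~Hager and J.~Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators}, Math. Ann. \textbf{342} (2008), 177--243.

\bibitem{HKPV} J.~B.~Hough, M.~Krishnapur, Y.~Peres and B.~Vir\'ag, \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}, American Mathematical Society, 2009.

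\bibitem{Kr} M.~Krishnapur, \emph{From random matrices to random analytic functions}, Ann. Probab. \textbf{37} (2009).

\bibitem{MO} A.~Maltsev and M.~Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, arXiv:2310.11429.

\bibitem{MS} A.~Melin and J.~Sj\"ostrand, \emph{Determinants of pseudodifferential operators and complex deformations of phase space}, Methods Appl. Anal. \textbf{9} (2002), 177--237.

\bibitem{NV} S.~Nonnenmacher and M.~Vogel, \emph{Local eigenvalue statistics of one-dimensional random nonselfadjoint pseudodifferential operators}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem{Ol} I.~Oltman, \emph{A probabilistic Weyl-law for perturbed Berezin--Toeplitz operators}, J. Spectr. Theory \textbf{13} (2023).

\bibitem{Vo} M.~Vogel, \emph{Almost sure Weyl law for quantized tori}, arXiv:1912.08876.

\bibitem{VZ} M.~Vogel and O.~Zeitouni, \emph{Deterministic equivalence for noisy perturbations}, arXiv:2001.09024.

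\bibitem{Zh} L.~Zhang, \emph{Bulk universality for deformed GinUEs}, preprint (2024).

\bibitem{Zw} M.~Zworski, \emph{A remark on a paper of E.~B.~Davies}, Proc. Amer. Math. Soc. \textbf{129} (2001), 2955--2957.

\end{thebibliography}
\end{document}
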